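\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\eps{\varepsilon}
\newcommand\Fav{\operatorname{Fav}}
\newcommand\side{\operatorname{side}}
\newcommand\Tu{{\mathcal{T}}}
\newcommand\K{{\mathcal{K}}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Besicovitch's theorem up to the Marstrand threshold]{The Besicovitch projection theorem up to the Marstrand threshold for sets porous on lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

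\begin{abstract}
Let $E$ be a bounded planar set which is porous on lines, and let $P$ be its one-dimensional packing content down to scale $\delta$. We show that the $\delta$-neighbourhood of $E$ has Favard length $O(P \log^{-1+\eps}\frac1\delta)$ for every $\eps>0$. No self-similarity, randomness, Ahlfors regularity or finiteness of length is assumed, and the bound is sharp in both parameters apart from the $\eps$. In particular, almost every projection of such a set is null as soon as it has $\sigma$-finite packing measure for the gauge $r\log^{-a}\frac1r$ with $a<1$. By Marstrand's theorem this fails for every $a>1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The theorems of Besicovitch and Marstrand}

This paper is about the planar sets that fall between the two classical projection theorems. We begin by recalling what those theorems say.

\begin{definition}[Favard length]
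The \emph{Favard length} $\Fav(E)$ of a Borel set $E\subset\R^2$ is the average, over all directions, of the length of the orthogonal projection of $E$. We write $E_\delta$ for the $\delta$-neighbourhood of $E$.
\end{definition}

Besicovitch \cite{besi} proved that $\Fav(E)=0$ when $E$ is purely unrectifiable and has finite length. Marstrand's theorem \cite{marstrand}, in the form given by Mattila \cite{mattila90}, goes the other way: for any probability measure $\sigma$ on $E$,
\begin{equation}\label{energy}
\Fav(E)\geq c\Big(\iint\frac{d\sigma(z)\,d\sigma(z')}{|z-z'|}\Big)^{-1}.
\end{equation}
Consider the gauge functions
$$h_a(r):=r\log^{-a}\tfrac1r.$$
Besicovitch's theorem concerns sets of size $h_0$, while \eqref{energy} gives positive projections for sets of size $h_a$ with $a>1$. Neither applies when $0<a\leq1$. To extend Besicovitch's theorem across this range one needs a quantitative version of it which has the optimal rate of decay, and in which the size of the set enters linearly.

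\subsection{A sharp quantitative projection theorem}

We obtain such a theorem when pure unrectifiability is assumed in the following scale-invariant form. The terminology is that of \cite{cohen}.

\begin{definition}[Porosity on lines]
Let $0<\nu<1$. A set $E\subset\R^2$ is \emph{$\nu$-porous on lines} if every line segment $S$ contains a point whose distance from $E$ is at least $\nu$ times the length of $S$.
\end{definition}

Every uniformly disconnected set is porous on lines. The property passes to subsets, and it requires no homogeneity of any kind.

\begin{definition}[Packing content]
For $0<\delta\leq1$, let $P_\delta(E)$ be the supremum of $\sum r_i$ over all families of disjoint closed balls $B(z_i,r_i)$ with $z_i\in E$ and $\delta\leq r_i\leq1$.
\end{definition}

\begin{theorem}[Quantitative projection theorem]\label{main}
Let $E\subset[0,1]^2$ be $\nu$-porous on lines. Then for all $\eps>0$ and $0<\delta<1/2$,
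$$\Fav(E_\delta)\leq C_{\nu,\eps}\,\frac{P_\delta(E)}{\log^{1-\eps}\frac1\delta}.$$
\end{theorem}

\begin{corollary}[Besicovitch's theorem for sets of infinite length]\label{qual}
Suppose that $E\subset\R^2$ is porous on lines and has $\sigma$-finite packing measure for the gauge $h_a$, for some $0\leq a<1$. Then almost every orthogonal projection of $E$ has measure zero.
\end{corollary}

\begin{proof}
The set is a countable union of sets $E'$, each lying in a unit square and having finite $h_a$-packing premeasure (see \cite[Ch.~5]{mattila} for the definitions). For each of these, $P_\delta(E')=O(\log^a\frac1\delta)$. Apply Theorem \ref{main} with $\eps<1-a$ and let $\delta\to0$.
\end{proof}

Let us place Theorem \ref{main} among earlier results. Tao \cite{tao} quantified Besicovitch's theorem for general sets of finite length, with a rate of inverse tower type in the standard examples. Following work of Orponen \cite{orponen}, D\k{a}browski \cite{dabrowski} proved a quantitative theorem for all Ahlfors regular sets. It needs no porosity, and for the four-corner Cantor set at $\delta=4^{-n}$ it gives a negative power of $\log\log\log n$.

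Polynomial rates have relied on additional structure. For the four-corner set, Nazarov, Peres and Volberg \cite{npv} obtained $n^{-1/6+\eps}$, and other self-similar sets are treated in \cite{blv}. Marshall and Uriarte-Tuero \cite{mut} have just reached $n^{-1}\log^{O(1)}n$ for the four-corner set, which for that set is more precise than our bound. Self-similar sets with exponent arbitrarily close to $1$ are constructed in \cite{jmmr}. For random Cantor sets the lower bound \eqref{energy} is attained, by Peres and Solomyak \cite{ps} and, in a setting which allows infinite length, by Chang, D\k{a}browski and Del Nin \cite{cdd}. Particular sets with null projections and with size close to the Marstrand threshold were constructed in \cite{jm,ps2}. Theorem \ref{main} says that the rate found in the random models is shared, up to the $\eps$, by every set that is porous on lines.

\subsection{Example: Cantor sets and analytic capacity}

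Consider a four-corner Cantor set whose $k$th generation consists of $4^k$ squares of side $r_k$, where $1/4\leq r_{k+1}/r_k\leq1/3$. All such sets are porous on lines with the same constant.

If $r_k$ is comparable to $4^{-k}k^a$, the set has finite $h_a$-packing measure, and for $a>1$ it has positive Favard length by \eqref{energy}. So Corollary \ref{qual} is false for $a>1$. If $4^kr_k=\min((4/3)^k,P)$ with $1\leq P\leq\log\frac1\delta$, then $P_\delta(E)=O(P)$, and \eqref{energy} gives $\Fav(E_\delta)\geq cP/\log\frac1\delta$. So Theorem \ref{main} is sharp up to the $\eps$ throughout its range. The $\eps$ cannot be deleted even when $P=1$, by the lower bound of Bateman and Volberg \cite{bv}.

The open half of Vitushkin's conjecture predicts that a compact set of positive Favard length has positive analytic capacity; see \cite{ct,dabrowski}. We obtain the following case.

\begin{corollary}[A case of Vitushkin's conjecture]\label{vit}
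Let $E$ be compact and porous on lines. Suppose that $E$ carries a measure $\sigma$ with $C^{-1}h(r)\leq\sigma(B(z,r))\leq Ch(r)$ for $z\in E$ and $0<r\leq1$, where $h(r)/r$ is positive and non-decreasing. If $\Fav(E)>0$, then $\int_0^1(h(r)/r)^p\frac{dr}r<\infty$ for every $p>1$, and $E$ has positive analytic capacity.
\end{corollary}

\begin{proof}
We have $P_\delta(E)=O(\delta/h(\delta))$, so Theorem \ref{main} gives $h(\delta)/\delta=O(\log^{\eps-1}\frac1\delta)$. A compact set of positive Hausdorff $h$-measure has positive analytic capacity when the integral converges for $p=2$, by \cite{mattila96}.
\end{proof}

\begin{remark}
We do not prove Vitushkin's conjecture in general, or even for all sets porous on lines. Our argument uses a lower bound on densities. This is why packing measure rather than Hausdorff measure appears above. The endpoint $a=1$ of Corollary \ref{qual} is also left undecided.
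\end{remark}

\begin{definition}[Asymptotic notation]
We write $X\lesssim Y$ or $X=O(Y)$ when $|X|\leq CY$ with $C$ depending only on $\nu$ and $\eps$, and $X\sim Y$ when $X\lesssim Y\lesssim X$. Once the large parameter $N$ has been introduced, $X\lessapprox Y$ means $X\lesssim Y\log^{O(1)}N$. The total mass of a measure $\mu$ is $\|\mu\|$, and $|\cdot|$ denotes Lebesgue measure on $\R$.
\end{definition}

\subsection{Organisation of the paper}

In Section \ref{reduce} we reduce to a statement about one measure. It says that the projected density can stay below $\lambda$ for $N$ scales only on a set of directions of measure about $\lambda/N$. The proof of this has two halves.

The first half shows that in such a direction, the pieces of the measure in a typical long tube project to an almost perfect tiling, with error about $\lambda/N$. Porosity yields a smoothing estimate (Section \ref{conv}). From it we deduce that overlaps created at different scales survive and accumulate, so that there can be few of them (Section \ref{persist}). An entropy identity then shows that there are also few gaps (Section \ref{entropy}).

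The second half shows that a tiling with error $\zeta$ can only occur on a set of directions of measure about $\zeta$. We choose a suitable window in Section \ref{window}. In Section \ref{conclude} we let the slope of the projection be complex. The overlap across a horizontal line is then the imaginary part of a holomorphic function with values in the upper half-plane. The tiling property forces this function to be close to a real constant, which can only happen on a small set.

\section{Reduction to a single measure}\label{reduce}

For $z=(x,y)$ we write $\pi_\theta z:=x-\theta y$. By the symmetries of the square, it is enough to bound $\int_0^1|\pi_\theta E_\delta|\,d\theta$. We fix $0<\eps<1/100$.

\begin{definition}[Good points]
Given a measure $\mu$ and a slope $\theta$, a point $z$ in the support of $\mu$ is \emph{$(\lambda,k)$-good} if $\pi_\theta\mu(I)\leq\lambda|I|$ for every interval $I\ni\pi_\theta z$ with $|I|\geq2^{-k}$.
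\end{definition}

\begin{proposition}[Few directions have bounded density]\label{key}
Let $N$ be large in terms of $\nu,\eps$. Let $\mu$ be a measure whose support $X\subset[0,1]^2$ is finite and $\nu$-porous on lines, and suppose that
\begin{equation}\label{floor}
\mu(B(z,r))\geq r\qquad(z\in X,\ 2^{-N}\leq r\leq1).
\end{equation}
Let $\lambda>0$, and let $G\subset[0,1]$ be a measurable set of slopes for each of which the $(\lambda,N)$-good points have mass at least $\|\mu\|/\log^2N$. Then $|G|\leq N^{20\eps}\lambda/N$.
\end{proposition}

The packing content is used to arrange \eqref{floor}.

\begin{lemma}[A measure with a density floor]\label{floorlem}
Let $X$ be finite and let $\delta\leq\rho$ be powers of two. There is a measure $m$ on $X$ with $m(B(z,r))\geq r/4$ for $z\in X$ and $2\delta\leq r\leq\rho$, such that $\|m\|\leq2\sum r_i$ for some disjoint balls $B(z_i,r_i)$ with $z_i\in X$ and $\delta\leq r_i\leq\rho$.
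\end{lemma}

\begin{proof}
Start from $m=0$ and take $r=\delta,2\delta,\dots,\rho$ in turn. As long as some $z\in X$ has $m(B(z,2r))<r$, add mass $r$ at $z$ and record the ball $B(z,r)$. Then go through the recorded balls in reverse order, keeping each one that is disjoint from those already kept. A rejected ball meets a kept ball $B(z,r)$ recorded after it, so its centre lies in $B(z,2r)$. The balls rejected on account of $B(z,r)$ therefore have total radius less than $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
We may take $\delta=2^{-n}$ with $n$ large. Put $P:=P_\delta(E)\geq1$. Fix a maximal $\delta$-separated subset of $E$. For each $\theta$, select from it greedily a maximal subset with $\delta$-separated projections, and let $\omega_\theta$ give mass $\delta$ to each selected point. Then $\|\omega_\theta\|\sim|\pi_\theta E_\delta|$, and
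\begin{equation}\label{onept}
\pi_\theta\omega_\theta(I)\leq2|I|\qquad(|I|\geq\delta).
\end{equation}
Let $\omega:=\int_0^1\omega_\theta\,d\theta$ and $F:=\|\omega\|$. We must show that $F\lesssim n^{21\eps}P/n$, and we may assume that $F\geq P/n$.

Let $Q_k(z)$ be the dyadic square of side $2^{-k}$ containing $z$, and set
$$p_k(z,\theta):=\frac{\omega_\theta(Q_k(z))}{\omega(Q_k(z))},\qquad\mathcal E_k:=\iint\log p_k\,d\omega_\theta\,d\theta.$$
By Jensen's inequality $\mathcal E_k$ is non-negative and non-decreasing. Only $O(2^kP)$ squares of side $2^{-k}$ meet $E$, so \eqref{onept} gives $\mathcal E_k\leq F\log(CP/F)\lesssim F\log n$. Hence there are $k_1$ and $k_2=k_1+N<n$, with $N\sim n/\log n$, such that $\mathcal E_{k_2}-\mathcal E_{k_1}\leq F$. Since $\iint(p_{k_1}/p_{k_2})\,d\omega_\theta\,d\theta\leq F$, it follows that $\iint\log^+(p_{k_2}/p_{k_1})\,d\omega_\theta\,d\theta\leq2F$.

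For each dyadic square $S$ of side $\rho=2^{-k_1}$, apply Lemma \ref{floorlem} to the support of $\omega|_S$ to obtain $m_S$, and put $\mu_S:=\omega|_S+(F/P)m_S$. Sorting the squares into $O(1)$ separated families gives $\sum_S\|\mu_S\|\lesssim F$. On $S$ the function $p_{k_1}$ depends only on $\theta$; we call it $p_S(\theta)$. Discard each pair $(z,\theta)$, with $z\in S$, for which one of the following holds:
\begin{itemize}
\item $\|\mu_S\|>C\omega(S)$, or $p_{k_2}(z,\theta)>Cp_S(\theta)$;
\item $p_S(\theta)<1/8$, or $p_S(\theta)>n^2$;
\item $\pi_\theta\mu_S(I)>C^2|I|/p_S(\theta)$ for some interval $I\ni\pi_\theta z$ with $|I|\geq2^{-k_2}$.
\end{itemize}
With respect to $d\omega_\theta\,d\theta$, the first item removes measure $O(F/C)$. The second removes at most $F/8+O(P/n^2)$, since $p_S(\theta)>n^2$ forces $\omega(S)\lesssim\rho/n^2$. If $\|\mu_S\|\leq C\omega(S)$, the intervals in the third item have a union of length $O(\omega_\theta(S)/C)$, so by \eqref{onept} that item removes a further $O(F/C)$. For a large constant $C$, at least $F/2$ remains.

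We can therefore find $S$ and a power of two $p$ such that the remaining pairs with $z\in S$ and $p\leq p_S(\theta)<2p$ have measure $\gtrsim\omega(S)/\log n$, with $\|\mu_S\|\lesssim\omega(S)$. Enlarge this set of pairs by replacing each $z$ with $Q_{k_2}(z)$. On the enlarged set $p_{k_2}\lesssim p$, so its $d\omega\,d\theta$ measure is $\gtrsim\|\mu_S\|/(p\log n)$. The slopes involved form a set of measure at most $1/p$. Thus there is a set $G$ with $|G|\gtrsim1/(p\log n)$ over which each slice has $\mu_S$-mass $\gtrsim\|\mu_S\|/\log n$.

Rescale $S$ to the unit square and multiply $\mu_S$ by $4P/(F\rho)$. Then \eqref{floor} holds, and the points of these slices are $(\lambda,N)$-good with $\lambda\sim P/(Fp)$. Proposition \ref{key} gives $1/(p\log n)\lesssim N^{20\eps}P/(FpN)$, as required.
\end{proof}

The rest of the paper proves Proposition \ref{key}. We argue by contradiction. The existence of a good point shows that $1\leq\|\mu\|\lesssim\lambda$, so we are assuming that
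\begin{equation}\label{contra}
N^{-1}\leq N^{20\eps}\lambda/N<|G|\leq1.
\end{equation}

\section{A smoothing estimate}\label{conv}

We first show that convolution reduces the $L^2$ norm of any function living near $X$. This is an elementary relative of the inverse theorems of Hochman \cite{hochman} and Shmerkin \cite{shmerkin}, and of the additive energy bounds in \cite{dz,cladek}.

\begin{lemma}[Flattening]\label{flatten}
There is $c=c(\nu)>0$ with the following property. Let $r\leq\rho$, and let $b$ be a measure supported on a set of diameter at most $\rho$, with $b(B)\leq m$ for every ball $B$ of radius $r$. If $u$ is supported within distance $r$ of $X$, then
$$\|u*b\|_2\leq C_\nu\|b\|^{1-c}m^c(\rho/r)^{c/2}\|u\|_2.$$
\end{lemma}

\begin{proof}
The claim is trivial when $\rho/r$ is bounded. So we may assume that $\rho/r$ is large, that the claim holds for diameters at most $\rho/2$, and that $\|b\|=1$. Put $s:=\rho/100$ and $\Gamma:=C_\nu m^c(\rho/r)^{c/2}$.

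Suppose first that some ball of radius $2s$ has mass at least $0.99$. Split $b$ into its part in this ball and nine further parts of diameter at most $\rho/2$. Let the parts have masses $p_i$ and diameter bounds $\rho_i$. By induction and Jensen's inequality,
$$\frac{\|u*b\|_2}{\Gamma\|u\|_2}\leq\sum_ip_i^{1-c}\Big(\frac{\rho_i}\rho\Big)^{c/2}\leq\Big(\sum_ip_i^{1/2}\Big(\frac{\rho_i}\rho\Big)^{1/4}\Big)^{2c}\leq(25^{-1/4}+0.3)^{2c}\leq1.$$

Now suppose there is no such ball. For a small $\alpha>0$, split $b$ into $K=O(\alpha^{-2})$ parts of mass $p_i$ and diameter at most $\alpha s$, and pick a point $t_i$ in each. Then $\sum_{|t_i-t_j|\geq s}p_ip_j\geq0.01$. The function $U(z):=\|u\|_{L^2(B(z,(1+\alpha)s))}$ is supported within $3s$ of $X$. Applying the inductive hypothesis to restrictions of $u$ gives
\begin{equation}\label{loc}
\|u*b\|_{L^2(B(z,s))}\leq\Gamma\sum_ip_i^{1-c}U(z-t_i).
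\end{equation}
If $|t|\geq s$, then by porosity $U$ vanishes at one of the points $z+kt$ with $0\leq k\leq\lceil5/\nu\rceil$, whatever $z$ may be. Telescoping gives $\|U-U(\cdot-t)\|_2^2\geq c_0\|U\|_2^2$, with $c_0=c_0(\nu)>0$. We square \eqref{loc}, integrate in $z$, and use $\sum p_i^{1-c}\leq K^c$ to obtain
$$\|u*b\|_2^2\leq\Gamma^2(1+\alpha)^2\big(K^{2c}-c_0/200\big)\|u\|_2^2.$$
Choosing first $\alpha$ and then $c$ small closes the induction.
\end{proof}

Fix a smooth even function $\varphi\geq0$ of integral one, supported in $[-2,2]$ and positive on $[-1,1]$. Write $\varphi_r(x):=r^{-1}\varphi(x/r)$.

When two small squares are far apart, changing $\theta$ essentially translates one projection relative to the other. This linearisation is familiar from the distance set problem; see for instance \cite{ks}. Together with Lemma \ref{flatten}, it shows that the overlap of the two projections hardly depends on the resolution at which it is measured.

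\begin{lemma}[Smoothing]\label{smooth}
There is an integer $\ell\sim\log N$, with $\ell\geq\log_2N$, for which the following holds. Let $r\geq2^{-N}$ and $2^\ell r\leq\rho\leq1$ be powers of two, and let $d\geq\rho^4/r^3$. Suppose that:
\begin{itemize}
\item $\sigma\leq\mu$ is a measure with $\sigma(Q)\leq N^2\side(Q)$ for all dyadic squares of side at least $r$;
\item $u(z,\theta)\in[0,1]$ is constant in $\theta$ on each interval of a grid of mesh at least $\rho/d$;
\item $a(z,z',\theta)\in[0,1]$ depends on $z,z'$ only through their dyadic squares of side $\rho$, and vanishes unless $|y-y'|\geq d$ and the square of $z$ contains an $(N^2,\log_2\frac1\rho)$-good point.
\end{itemize}
Then, with $\psi:=\varphi_r-\varphi_{2r}$,
$$\int_0^1\Big|\iint a(z,z',\theta)\,u(z,\theta)\,\psi(\pi_\theta(z-z'))\,d\sigma(z)\,d\sigma(z')\Big|\,d\theta\leq N^{-20}.$$
\end{lemma}

Note that $a$ may depend on $\theta$ in an arbitrary measurable way.

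\begin{proof}
For a dyadic square $Q$ of side $\rho$, let $\sigma_Q:=\sigma|_Q$ and define
$$A(Q,\theta):=\rho^{-3}\sigma(Q)^2\big\||\psi|*\pi_\theta\sigma_Q\big\|_2^2,\qquad Z(Q,\theta):=\rho^{-3}\int|\hat\psi|^2|\widehat{\pi_\theta\sigma_Q}|^4.$$
The growth bound on $\sigma$ gives
$$\int_{-1}^2A\,d\theta\lesssim\frac{N^4}\rho\iint\frac{d\sigma_Q\,d\sigma_Q}{|z-z'|+r}\lesssim N^9.$$
For $Z$ we change variables to $\xi=(t,-t\theta)$ and use $\hat\psi(0)=0$. With $\kappa_r:=r^{-2}1_{B(0,r)}$, this gives
$$\int_{-1}^2Z\,d\theta\lesssim\frac r{\rho^3}\int\frac{|\hat\sigma_Q(\xi)|^4}{(1+r|\xi|)^{10}}\,d\xi\lesssim\frac r{\rho^3}\|\kappa_r*\sigma_Q*\sigma_Q\|_2^2\lesssim N^8(r/\rho)^c.$$
The second inequality follows from Plancherel's theorem on each frequency ball of radius $\sim1/r$, because $\sigma_Q*\sigma_Q$ dominates all its modulations. The third is Lemma \ref{flatten}.

Consider two squares $Q,Q'$ whose centres $w,w'$ differ in height by $D$, where $|D|\geq d/2$. They can contribute only when $\theta$ lies in the interval $\Theta:=\{|\pi_\theta(w-w')|\leq3\rho\}$, of length $6\rho/|D|$. This splits into $O(1)$ intervals on each of which $u$ is independent of $\theta$. Fix one of these, and any $\theta_0\in\Theta$. For $z\in Q$, $z'\in Q'$ and $\theta\in\Theta$,
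$$\pi_\theta(z-z')=\pi_{\theta_0}(z-z')-(\theta-\theta_0)D+O(\rho^2/d).$$
So, up to an error $O(N^4r)$, the contribution of $Q\times Q'$ is at most $|g((\theta-\theta_0)D)|$ in size. Here $g$ is the convolution of $\psi$, $\pi_{\theta_0}(u\sigma_Q)$ and the reflection of $\pi_{\theta_0}\sigma_{Q'}$. By Plancherel and Cauchy--Schwarz, $\|g\|_2^4\lesssim\rho^6A(Q,\theta_0)Z(Q',\theta_0)$. We apply Cauchy--Schwarz in $\theta$ and then average over $\theta_0$. The total contribution of the pair is thus
$$\lesssim\rho\int_\Theta\Big(\big(A(Q,\theta_0)Z(Q',\theta_0)\big)^{1/4}+N^4r/\rho\Big)\,d\theta_0.$$

For fixed $\theta_0$, each square belongs to $O(N^2)$ contributing pairs with $\theta_0\in\Theta$. Indeed, take the such pair with $|D|$ largest, and a slope $\theta\in\Theta$ at which its weight is non-zero. Under $\pi_\theta$ all the partners project to within $O(\rho)$ of a good point, and \eqref{floor} bounds their number. By \eqref{floor} again, there are $O(N/\rho)$ squares in all. Summing with H\"older's inequality gives the bound $N^{O(1)}(r/\rho)^{c/4}$. This is at most $N^{-20}$ if $\ell$ is a large enough multiple of $\log N$.
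\end{proof}

\section{Persistence of overlaps}\label{persist}

If overlaps persist to all finer scales, then those created at different scales add up, and at a good point their sum cannot exceed $\lambda$. The difficulty is that overlap might migrate to the lines on which the density has become large. We cannot simply delete those lines, because Lemma \ref{smooth} allows a cutoff $u$ on only one of the two factors.

\begin{proposition}[Overlaps are summable]\label{survive}
Let $100\ell\leq T\leq\log^2N$. For each $T\leq k\leq N$, let $a_k(z,z',\theta)\geq0$ be symmetric in $z,z'$, and depend on them only through their dyadic squares $Q,Q'$ of side $2^{\ell-k}$. Suppose that $\sum_{Q'}a_k(Q,Q',\theta)\leq1$, and that $a_k$ vanishes unless $2^{T-\ell-k}\leq|y-y'|\leq2^{T-k}$. Then
$$\sum_k\int_G\iint_{z,z'\ (4\lambda,k)\text{-good}}a_k\,\varphi_{2^{-k}}(\pi_\theta(z-z'))\,d\mu\,d\mu\,d\theta\lessapprox\lambda|G|\|\mu\|.$$
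\end{proposition}

\begin{proof}
We may restrict $k$ to a progression $k_t=k_0+t\ell\leq N$. Write $r_t:=2^{-k_t}$, and relabel $a_{k_i}$ as $a_i$. We use three indicator functions of $z\in X$, each non-increasing in $t$.
\begin{itemize}
\item $g_t(z)=1$ if $Q_{k_t}(z)$ contains a $(4\lambda,k_t)$-good point.
\item $\chi_t(z)=1$ if $\mu(Q)\leq8\lambda\side(Q)$ for every dyadic square $Q\ni z$ of side at least $r_t$. This does not depend on $\theta$.
\item For $t\geq i$, we put $o_{i,t}(z)=1$ if $\chi_t(z)=1$ and, for every $i\leq s\leq t$,
$$\mu\{z':|y'-y_s|\leq3r_{i-1},\ |\pi_{\theta_s}(z'-z_s)|\leq10r_s\}\leq104\lambda r_s.$$
Here $z_s=(x_s,y_s)$ is the centre of $Q_{k_s}(z)$, and $\theta_s$ is $\theta$ rounded down to a multiple of $r_s/r_{i-1}$.
\end{itemize}
Thus $o_{i,t}$ records goodness within a thin horizontal layer only. The rounding moves $\pi_\theta(z'-z_s)$ by at most $3r_s$, and so $g_t\leq o_{i,t}\leq\chi_t$.

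We have the two pointwise bounds
\begin{align}
\int a_i\,o_{i,t}(z')\,\varphi_{r_t}(\pi_\theta(z-z'))\,d\mu(z')&\lesssim\lambda,\label{one}\\
\sum_{i\leq t}o_{i,t}(z)\int a_i\,o_{i,t}(z')\,\varphi_{r_t}(\pi_\theta(z-z'))\,d\mu(z')&\lesssim T\lambda.\label{tree}
\end{align}
For \eqref{one}, the definition of $o_{i,t}$ shows that each square $Q'$ of side $r_{i-1}$ contributes $O(\lambda)$ times its weight. For \eqref{tree}, let $i_0$ be least with $o_{i_0,t}(z)=1$, and use \eqref{one} when $i<i_0+T$. The remaining terms involve only points with $|y-y'|\leq r_{i_0-1}$, and $\sum_ia_i\leq2$. Their sum is $O(\lambda)$ because $o_{i_0,t}(z)=1$.

Define the symmetric forms
$$\langle u,v\rangle_{i,t}:=\int_G\iint a_i\,u(z)v(z')\,\varphi_{r_t}(\pi_\theta(z-z'))\,d\mu\,d\mu\,d\theta,$$
and abbreviate $o_{i,s}$ to $o_s$ inside them. Let $i\leq s<t\leq s+4$, and let $0\leq u\leq\chi_t$ be a function of $\chi_t$ and $o_i,\dots,o_t$. Then
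\begin{equation}\label{sp}
\langle g_{s-1}u,g_{s-1}\chi_t\rangle_{i,t}=\langle g_{s-1}u,g_{s-1}\chi_t\rangle_{i,s}+O(N^{-19}).
\end{equation}
To see this, apply Lemma \ref{smooth} for each $r_t\leq r<r_s$, with $\sigma=\chi_t\mu$, $\rho=r_{s-1}$ and $d=2^{T-\ell}r_i\geq2^{98\ell}r_{i-1}$. The factors $g_{s-1}$ are absorbed in the weight. The function $u$ is constant on a grid of slopes of mesh $r_t/r_{i-1}\geq\rho/d$.

We use \eqref{sp} only $O(N^2)$ times, so by \eqref{contra} its errors are negligible and we omit them. We extend the indicators to be constant after the last time, and put
$$m_t:=\int_G\int(g_{t-2}-g_{t+4})\,d\mu\,d\theta,\qquad\text{so that}\qquad\sum_tm_t\lesssim|G|\|\mu\|.$$

We first control the overlap in which exactly one point has failed its layer test:
$$U_{i,t}:=\langle g_{t-2}o_t,\ g_{t-2}(\chi_t-o_t)\rangle_{i,t}.$$
This is taken to be zero after the last time. Let $s\geq i$ and $s+2\leq t\leq s+4$. Since $g_{t-2}\leq o_{t-2}$, \eqref{sp} gives
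$$U_{i,t}\leq\langle g_{s-1}\chi_t,\ g_{s-1}\chi_t(o_{t-2}-o_t)\rangle_{i,t}\leq\langle g_{s-2}\chi_s,\ g_{s-2}(o_{t-2}-o_t)\rangle_{i,s}.$$
Sum over the three values of $t$ and split $\chi_s=o_s+(\chi_s-o_s)$. This yields
$$U_{i,s+2}+U_{i,s+3}+U_{i,s+4}\leq2\langle o_s,\ o_s(g_{s-2}-g_{s+4})\rangle_{i,s}+2U_{i,s}.$$
On summing in $s$, each $U_{i,t}$ with $t\geq i+4$ appears three times on the left and only twice on the right. For $i\leq t<i+4$ we have $U_{i,t}\lesssim\lambda m_t$ by \eqref{one}. Summing in $i$ and using \eqref{tree}, we obtain
\begin{equation}\label{ubound}
\sum_{i\leq t}U_{i,t}\lesssim T\lambda|G|\|\mu\|,
\end{equation}
where the sum is over both $i$ and $t$.

Now let $B_{i,t}:=\langle g_{t-1}o_t,g_{t-1}o_t\rangle_{i,t}$. By \eqref{sp},
\begin{align*}
\langle g_{t-1}o_{t+1},g_{t-1}o_{t+1}\rangle_{i,t+1}+U_{i,t+1}&=\langle g_{t-1}o_{t+1},g_{t-1}\chi_{t+1}\rangle_{i,t}\\
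&\geq\langle g_{t-1}o_{t+1},g_{t-1}o_{t+1}\rangle_{i,t}.
\end{align*}
The first and last forms differ from $B_{i,t+1}$ and $B_{i,t}$ respectively only through points where $g_{t-1}-g_{t+1}=1$. So \eqref{tree} gives, for each $t$,
$$\sum_{i\leq t}B_{i,t+1}\geq\sum_{i\leq t}B_{i,t}-\sum_{i\leq t}U_{i,t+1}-O(T\lambda m_t).$$
At the last time, $\sum_iB_{i,t}\lesssim T\lambda|G|\|\mu\|$ by \eqref{tree}. Summing in $t$ and using \eqref{ubound}, we find that $\sum_iB_{i,i}\lesssim T\lambda|G|\|\mu\|$. Since $B_{i,i}\geq\langle g_i,g_i\rangle_{i,i}$, this is the claim.
\end{proof}

\section{Eliminating overlaps and gaps in long tubes}\label{entropy}

Take two copies of the dyadic grid on $\R$, translated by independent uniform elements of $[0,1]$. Let $I_k(z)$ be the interval of length $2^{-k}$ in the first grid that contains $\pi_\theta z$. Let $Y_j(z)$ be the interval of length $2^{-j}$ in the second grid that contains $y$.

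\begin{definition}[Overlap and gap costs]
We set
$$\Tu_{j,k}(z):=\{z':\pi_\theta z'\in I_k(z),\ y'\in Y_j(z)\},\qquad f_{j,k}(z):=2^k\mu(\Tu_{j,k}(z)).$$
The \emph{overlap cost} $V_{j,k}(z)$ is the $\mu$-average of $\log(f_{j,k}/f_{j+1,k})$ over the tube $\Tu_{j,k}(z)$. The \emph{gap cost} $H_{j,k}(z)$ is the $\mu$-average of $\log(f_{j,k+1}/f_{j,k})$ over the same tube.
\end{definition}

Thus $V$ is the entropy of the division of the tube into its upper and lower halves, and $H$ is $\log2$ minus the entropy of the division into left and right halves. Both lie in $[0,1]$. The use of such local entropies goes back at least to \cite{hs}.

\begin{proposition}[Long tubes nearly tile]\label{costs}
There is an integer $T_0\sim\log N$, with $T_0\geq100\log_2N$, such that for $T_0\leq T\leq4T_0$,
$$\E\int_G\sum_{T\leq k\leq N}\int_{(2\lambda,k)\text{-good}}(V_{k-T,k}+H_{k-T,k})\,d\mu\,d\theta\lessapprox N^\eps\lambda|G|\|\mu\|.$$
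\end{proposition}

\begin{proof}
Let $A_k$ be the set of $z$ for which $I_k(z)$ contains the projection of a $(2\lambda,k)$-good point. These sets decrease in $k$, and their points are $(4\lambda,k)$-good. Put $M:=|G|\|\mu\|$ and
$$\mathbf V(T):=\E\int_G\sum_k\int_{A_k}V_{k-T,k}\,d\mu\,d\theta,$$
and define $\mathbf H(T)$ in the same way. With $j=k-T$ we have
$$\int_{A_k}\log\frac{f_{j+1,k+1}}{f_{j,k}}\,d\mu=\int_{A_k}(H_{j,k}-V_{j,k+1})\,d\mu.$$
The left side telescopes in $k$. For each $z$ the final density is $O(\lambda)$, and initially $\int\log^+(1/f_{0,T})\,d\mu\lesssim1$. Therefore
\begin{equation}\label{hv}
\mathbf H(T)\leq\mathbf V(T+1)+O(M\log N).
\end{equation}

We next bound $\mathbf V(T)$ for $100\ell\leq T\lesssim\log N$. Put $k':=k-\ell-10$. Given the grid at level $k$, each $I_k$ lies in the middle half of $I_{k'}$ with probability $1/2$. At the cost of a factor $2$, we consider only such intervals. We separate the tubes $\Tu_{j,k}$ into two classes.

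Suppose first that $f_{j,k}\geq N^{-\eps}f_{j,k'}$. If $\Tu^\pm$ are the upper and lower halves of the tube $\Tu=\Tu_{j,k}$, then
$$\int_\Tu V_{j,k}\,d\mu\lesssim\log N\,\frac{\mu(\Tu^+)\mu(\Tu^-)}{\mu(\Tu)}+N^{-10}\mu(\Tu).$$
We may remove from $\Tu^\pm$ the points within $2^{1-j-\ell}$ of their horizontal edges, since such points have expected total mass $O(2^{-\ell}\|\mu\|)$ for each $k$. Call a dyadic square $Q$ of side $2^{\ell-k}$ \emph{interior} if it meets $X$, its dilate $5Q$ lies in one tube $\Tu_{j+1,k'}$, and $Q$ is at distance at least $2^{-j-\ell}$ from the horizontal edges of that tube. All the remaining points lie in interior squares. By \eqref{floor}, a tube $\Tu_{j,k'}$ contains $O(f_{j,k'})$ interior squares.

Give weight $a_k=c/f_{j,k'}$ to each pair of interior squares lying in opposite halves of the same $\Tu_{j,k'}$. For a small constant $c$ these weights satisfy the hypotheses of Proposition \ref{survive}. On the pairs under consideration, $1/\mu(\Tu)\lesssim N^\eps a_k\varphi_{2^{-k}}(\pi_\theta(z-z'))$. So this class contributes $\lessapprox N^\eps\lambda M$.

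Now consider the tubes with $f_{j,k}<N^{-\eps}f_{j,k'}$. If they form a proportion $p$, by number, of the subtubes of a given $\Tu_{j,k'}$, their mass is at most $N^{-\eps}p\,\mu(\Tu_{j,k'})$. Write $v=f_{j,k}/f_{j,k'}$. The unweighted average of $v\log v-v+1$ over the subtubes is $\gtrsim p$, and it equals the $\mu$-average of $\sum_{k'\leq k''<k}H_{j,k''}$ over $\Tu_{j,k'}$. When we sum over the tubes in $A_{k'}$ and over $k$, replacing $A_{k'}$ by $A_{k''}$ costs $O(\ell^2M)$.

Combining the two classes with \eqref{hv} gives
$$\mathbf V(T)\lessapprox N^\eps\lambda M+N^{-\eps}\max_{T-2\ell\leq T'\leq T}\mathbf V(T').$$
Iterate this $\lceil1/\eps\rceil$ times, and finish with the trivial bound $\mathbf V\lesssim NM$. Together with \eqref{hv}, this proves the proposition with $T_0=(100+2\lceil1/\eps\rceil)\ell$.
\end{proof}

\section{Selecting a window}\label{window}

Fix a power of two $L\sim N^{\eps/100}$, and put
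$$\beta:=L^{-100},\qquad\zeta:=N^{4\eps}\lambda/N,\qquad R:=2^{2T_0}.$$
By \eqref{contra} we have $N^{-1}\leq\zeta\lesssim\beta^{16}$. Also $N^{200}\leq R\leq N^{O(1)}$.

We now look for a place where the measure nearly tiles for many slopes. We also want it to have some vertical spread, but to be nearly horizontal at most nearby points.

\begin{proposition}[A good window]\label{win}
Let $W\geq100$ be a constant. There exist a measure $\mu'$ supported on a $\nu$-porous on lines subset of $\{|y|\leq R\}$, a power of two $h_0\geq100W/\nu$, and a set $G_1\subset G$ with $|G_1|\gtrapprox|G|$, such that the following hold for each $\theta\in G_1$.
\begin{itemize}
\item[(i)] (Few gaps) There are $c_\theta\in[1,2]$ and a grid of mesh $1/R$ such that each cell meeting $[-W,W]$ has $\pi_\theta\mu'$-mass $(1+O(\beta))c_\theta/R$, apart from \emph{exceptional} cells of total length and total mass $O(\zeta)$.
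\item[(ii)] (Few overlaps) There is a grid of mesh $R^{-1/2}$ such that, after removing mass $O(\zeta)$, any two points over the same cell meeting $[-W,W]$ have $|y-y'|\leq1$.
\item[(iii)] (Vertical spread) We have
\begin{gather*}
\mu'\{|\pi_\theta|\leq1,\ |y|>h_0\}\gtrsim\beta,\qquad\mu'\{|\pi_\theta|\leq1,\ |y|\leq h_0/2\}\gtrsim\beta^{1/2},\\
\mu'\{|\pi_\theta|\leq W,\ |y|>h_0/\beta\}\lesssim\beta.
\end{gather*}
\item[(iv)] (Places to cut) Let $w\in[1/R,1/4]$ be a power of two. Every unit interval in $[-W,W]$ contains an interval $I$ of length $w$ such that all but $O(\beta w)$ of the mass of $\pi_\theta^{-1}I$ lies in a horizontal strip of height $wh_0/\beta$.
\end{itemize}
Here the implied constants may depend on $W$.
\end{proposition}

\begin{proof}
Let $D_k$ be the set of $z\in X$ whose projection is within $2^{-k}$ of that of a $(\lambda,k)$-good point. These sets decrease in $k$, consist of $(2\lambda,k)$-good points, and have mass at least $\|\mu\|/\log^2N$. We choose at random the two grids, a slope $\theta\in G$, an integer $k\in[\log^2N,N-\log^2N]$ and a point $z\in D_k$, according to the normalised restriction of the product measure. Fix an integer $s_0=O(1)$ with $2^{s_0}\geq10W$, and put
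$$j:=k-2T_0,\qquad\Tu:=\Tu_{j,k-s_0}(z).$$
The points of $X\cap\Tu$ lie in $D_{k-s_0-1}$, and $\sum_k\mu(D_{k-s}\setminus D_{k+s})\leq2s\|\mu\|$. So, for any function $0\leq g(k,z)\leq1$ (which may depend on the grids and on $\theta$) and any $|s|\leq2T_0$,
\begin{equation}\label{transfer}
\E\,g(k+s,z),\quad\E\,\frac1{\mu(\Tu)}\int_\Tu g(k+s,\cdot)\,d\mu\ \leq\ \E\,g(k,z)+O\Big(\frac{\log^3N}N\Big).
\end{equation}
By Proposition \ref{costs}, $\E(V_{k-T,k}+H_{k-T,k})\lessapprox N^\eps\lambda/N$ for $T_0\leq T\leq4T_0$.

Call $z$ \emph{$(T,k)$-active} if the points with $|y'-y|>2^{T-k}$ carry more than a proportion $\beta$ of the mass of $\Tu_{k-4T_0,k}(z)$. Let $\phi(T)$ be the probability of this event; it is non-increasing in $T$. The average of $\log(f_{k-4T_0,k}/f_{k-T_0,k})$ over that tube is the average of a sum of $3T_0$ overlap costs. Hence
\begin{equation}\label{longs}
\E\log(f_{k-4T_0,k}/f_{k-T_0,k})\lessapprox N^\eps\lambda/N,
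\end{equation}
and in particular $\phi(T_0)\leq\beta$.

Let $T_1=O(1)$ be an integer with $2^{T_1}\geq100W/\nu$. We claim that $\phi(T_1)\gtrsim1$. Call $z$ \emph{$k$-quiet} if it is $(T_1,k)$-active for at most a tenth of the choices of grids. Let $s$ be a large constant. If $\phi(T_1)$ is small enough in terms of $s$, then \eqref{transfer} provides a tube $\Tu$ in which the gap costs are small and almost all points are $(k+s)$-quiet. We can then pick a $(k+s)$-quiet point $z_i$ in each of its subtubes of width $2^{-k-s-3}$, in order.

For some choice of grids, two consecutive points $z_i,z_{i+1}$ are both inactive and lie in the same tube $\Tu_{k+s-4T_0,k+s}$. Thus $|z_{i+1}-z_i|\lesssim2^{T_1-k-s}$. For a large integer $b=b(\nu)$, put $d_p:=\max_i|z_{i+b^p}-z_i|$. We have $d_{p+1}\leq(1-c)b\,d_p$ for some $c=c(\nu)>0$. Otherwise there would be a chain of $b$ nearly equal and nearly collinear steps in $X$, and its chord would violate porosity. It follows that $d_p\lesssim(1-c)^pb^p2^{T_1-k-s}$. On the other hand, the projections show that $d_p\gtrsim b^p2^{-k-s}$ for $1<b^p\leq2^s$. For large $s$ this is a contradiction, and the claim follows.

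Let $2^\Delta=\beta^{-1/2}$. Only $O(1)$ steps of size $\Delta$ are needed to pass from $T_1$ to $T_0$. So there is $T_1\leq T_*\leq T_0$ with
$$\phi(T_*)\gtrapprox1,\qquad\phi(T_*+\Delta)\leq\phi(T_*)/\log^2N.$$
Consider the following events, in which $k'$ ranges over $[k-s_0,k+2T_0]$.
\begin{itemize}
\item[(a)] The point $z$ is $(T_*,k)$-active, and $I_k(z)$ lies in the middle half of $I_{k-s_0}(z)$.
\item[(b)] For every $k'$, the point $z$ is not $(T_*+\Delta,k')$-active, and the points that are carry at most a proportion $2^{-s_0}/100$ of $\mu(\Tu)$.
\item[(c)] The sum of $V_{j',k'}+H_{j',k'}$ over all $k'$ and all $j'$ with $T_0\leq k'-j'\leq4T_0$ has average at most $N^{2\eps}\lambda/N$ over $\Tu$.
\item[(d)] We have $f_{k-4T_0,k}(z)\leq(1+\beta^2)f_{j,k}(z)$, and $y$ is at distance at least $\beta2^{-j}$ from the ends of $Y_j(z)$.
\end{itemize}
Event (a) has probability $\phi(T_*)/2$. By \eqref{transfer}, \eqref{longs} and Markov's inequality, each of the others fails with probability $o(\phi(T_*))$. So we may fix the grids, $k$ and $z$ in such a way that (a)--(d) hold on a set $G_1$ of slopes with $|G_1|\gtrapprox|G|$. On this set $1\lesssim f_{j,k-s_0}(z)\lesssim\lambda$, so after a further pigeonholing this density is constant to within a factor $2$.

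Restrict $\mu$ to the horizontal strip determined by $Y_j(z)$, move $z$ to the origin, and dilate by $2^k$. Normalise the mass so that the mean projected density $c_\theta$ of $\Tu$ lies in $[1,2]$. This defines $\mu'$, and we set $h_0:=2^{T_*}$.

We have $v\log v-v+1\gtrsim\beta^2(1+v)$ when $|v-1|>\beta$. Applying this to $v=f_{j,k+2T_0}/f_{j,k-s_0}$, the gap costs in (c) give (i). The overlap costs in (c) bound the average of $\log(f_{j,k+T_0}/f_{k,k+T_0})$. Removing the points at which this ratio is at least $2$ gives (ii).

The first part of (iii) follows from (a), (d) and (i). The other two parts follow from (i) and the inactivity of $z$ at $k'=k+\Delta+1$ and at $k'=k-s_0$. Here (d) ensures that the points near $z$ in height have not been lost in the restriction to the strip.

For (iv), use (b), (i) and (iii) to find a point over the middle half of the unit interval which is inactive at width $w$, has $|y|\leq h_0/\beta$, and lies over a grid interval $I$ of length $w$ and mass $O(w)$. This $I$ has the required property.
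\end{proof}

\section{Conclusion of the argument}\label{conclude}

Fix constants $0<\kappa<1$, $\alpha:=\kappa\eps/100$ and $W\geq100$, in this order, so that
$$R^{10\kappa}\leq\beta^{-1},\qquad L^{\alpha W}\geq N^{10}.$$
Apply Proposition \ref{win}. We may assume that $G_1$ has diameter at most $\nu/100$. By \eqref{contra},
\begin{equation}\label{big}
|G_1|\geq\zeta\beta^{-10},
\end{equation}
and we shall show that this is impossible.

For $\theta\in G_1$, define $\mu_\theta$ from $\mu'$ as follows. Keep only the mass over the non-exceptional cells meeting $[-W,W]$, and multiply it by $1+O(\beta)$ so that each such cell has mass exactly $c_\theta/R$.

Fix a line through the origin with slope parameter in $G_1$. For each power of two $h\geq h_0$ and each sign, apply porosity to the part of this line where $h/2\leq\pm y\leq h$. We obtain a height $y_\pm(h)$ in this range such that no $\mu_\theta$ has mass within $\nu h/10$ of that height. We call the horizontal line $\Lambda=\{y=y_\pm(h)\}$ a \emph{level of size $h$}. Its \emph{outer} side is the one not containing the origin. The \emph{overlap across $\Lambda$} is
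$$O_\Lambda(\theta,r,t):=\frac1r\,\mu_\theta\times\mu_\theta\big\{z\text{ outer},\ z'\text{ inner},\ |\pi_\theta(z-z')|\leq r,\ |\pi_\theta z|,|\pi_\theta z'|\leq t\big\}.$$
Pairs separated by a level have $|y-y'|>1$. So by (ii), counting separately the pairs that straddle a point of the grid,
\begin{equation}\label{end}
O_\Lambda(\theta,N^2/R,W)\lesssim\zeta+N^2R^{-1/2}\lesssim\zeta.
\end{equation}

If the projection has no gaps, then between an outer part and an inner part there must be a place where the two meet. This limits how quickly overlap can decay.

\begin{lemma}[Junctions]\label{junction}
Let $\theta\in G_1$, $N^2/R\leq r\leq r'\leq1/4$ and $t\leq W-2$. Then
\begin{equation}\label{harnack}
O_\Lambda(\theta,r',t)\lesssim\frac{r'}r\big(O_\Lambda(\theta,r,t+2)+\zeta\big).
\end{equation}
Also, let $F^+,F^-$ be the projections of the outer and inner parts of $\mu_\theta$. For intervals $I,I'\subset[-t,t]$ of length at least $r$,
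\begin{equation}\label{meet}
\min\Big(\frac{F^+(I)}{|I|},\frac{F^-(I')}{|I'|}\Big)\lesssim\frac{O_\Lambda(\theta,r,t+2)+\zeta}r.
\end{equation}
\end{lemma}

\begin{proof}
Cover $[-t-1,t+1]$ by consecutive intervals $I_n$ of length $r/2$, and put $p_n^\pm:=F^\pm(I_n)/r\lesssim1$. Call $n$ defective if $p_n^++p_n^-<1/8$. By (i) there are $O(\zeta/r)$ defective indices. Let
$$q_n:=1_{n\text{ defective}}+\sum_{|n'-n|\leq1}p_n^+p_{n'}^-,$$
so that $r\sum q_n\lesssim O_\Lambda(\theta,r,t+2)+\zeta$.

We claim that $\min(p_{n_1}^+,p_{n_2}^-)\lesssim\sum q_n$, where the sum runs over $n$ between $n_1$ and $n_2$ inclusive. We may assume that none of these indices is defective. If $p_{n_1}^-\geq p_{n_1}^+$, use $q_{n_1}$. If $p_{n_2}^+\geq p_{n_2}^-$, use $q_{n_2}$. Otherwise the dominant sign changes between two adjacent indices, and some $q_n$ is $\gtrsim1$.

The claim gives \eqref{meet} at once. It also gives $F^+(I)F^-(I)\lesssim(r')^2\sum_{I_n\cap I\neq\emptyset}q_n$ for each interval $I$ of length $3r'$. Summing over a cover of bounded overlap yields \eqref{harnack}.
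\end{proof}

\subsection{An extremal interval of slopes}

We now make an extremal choice, in the spirit of the two-ends reduction. A \emph{candidate} consists of a level $\Lambda$ of some size $h$, a dyadic interval $J\subset[0,1]$, an integer $3\leq t\leq W-2$, and a power of two $e\geq N^{-3}$, subject to
$$|J|\leq\beta^2/h_0,\qquad N^2/R\leq r:=h|J|\leq L^{-3}.$$
We put $G':=\{\theta\in G_1\cap J:O_\Lambda(\theta,r,t)\geq e\}$, and define the \emph{score} of the candidate to be
$$\frac{|G'|}{|J|}\,e^{1-\eps}\Big(\frac h{|J|}\Big)^\kappa L^{-\alpha t}.$$
A positive score requires $h\leq2R$ and $e\lesssim1$. So there are finitely many such candidates, and for them $1\leq(h/|J|)^\kappa\leq\beta^{-1}$.

By (iii) and \eqref{meet}, for each $\theta\in G_1$ one of the two levels of size $h_0$ has $O_\Lambda(\theta,\beta^2,3)\gtrsim\beta^3$. Hence some candidate has score at least $|G_1|\beta^4$. From now on we fix a candidate of maximal score. By \eqref{big} it has $e^{1-\eps}\geq\zeta\beta^{-5}L^{\alpha t}$. It follows that
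$$e\geq\zeta\beta^{-2},\qquad t\leq W/2,\qquad\varrho:=r/L\geq N^2/R,$$
where the last inequality uses \eqref{end} and \eqref{harnack}. Replacing $z$ by $-z$ if necessary, we may assume that $\Lambda$ lies above the origin.

Maximality has two consequences. First, let $\Lambda'$ be a level of size $h'\geq h$, and let $\eta\leq|J|$ be a power of two with $N^2/R\leq h'\eta\leq L^{-3}$. Comparing scores on each dyadic subinterval of $J$ of length $\eta$, we see that
\begin{equation}\label{max}
O_{\Lambda'}(\theta,h'\eta,t+10)\leq L^{30\alpha}\Big(\frac{h\eta}{h'|J|}\Big)^\kappa e
\end{equation}
fails on a subset of $G'$ of measure $O(L^{-\alpha}|G'|)$. Only $O(\log^2N)$ pairs $(\Lambda',\eta)$ are relevant. So \eqref{max} holds for all of them on a set $G''\subset G'$ with $|G''|\geq|G'|/2$. Combining \eqref{max} with \eqref{meet} and (iii), we get for $\theta\in G''$
\begin{equation}\label{outer}
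F^+(I)\lesssim\beta^{-1/2}Le\,|I|/r\qquad(I\subset[-t-4,t+4],\ |I|\geq r).
\end{equation}

Second, let $K_0=O(1)$ be a large power of two. Compare with the levels of size $K_0h$, keeping the same $r$ and $t$. Each of them has overlap at least $e/4$ on a subset of $G'$ of measure at most $4K_0^{-2\kappa}|G'|$. So we obtain the following.
\begin{itemize}
\item[$(*)$] For some $\theta\in G'$, the pairs lying between the two levels of size $K_0h$ contribute at least $e/2$ to $O_\Lambda(\theta,r,t)$.
\end{itemize}

\subsection{A holomorphic function}

Put $K:=L$ if $r\leq L^{-4}$, and $K:=K_0$ otherwise. Fix $\theta_0\in G''$. By (iv) for this slope, choose intervals $I_\pm\subset\pm[t+1,t+2]$ of length $L^2r$, with centres $x_\pm$. Let $\Omega_4$ be the complement of the strip between the two levels of size $Kh$. We divide the part of that strip where $|\pi_{\theta_0}|\leq t+3$ into three regions:
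\begin{itemize}
\item $\Omega_1$, the points above $\Lambda$ with $x_-<\pi_{\theta_0}z<x_+$;
\item $\Omega_2$, the points below $\Lambda$;
\item $\Omega_3$, the other points above $\Lambda$.
\end{itemize}
On these three regions, $|\pi_\theta-\pi_{\theta_0}|\leq Lr$ for all $\theta\in J$.

We use a version of the Cauchy kernel which is truncated at the scales $\varrho$ and $w:=10Lr$, and still has positive imaginary part:
$$\K(\xi):=\frac{-1}{w\sinh((\xi+i\varrho)/w)}.$$
Its real part is odd on $\R$. If $\xi+i\varrho=a+ib$ with $\varrho\leq b\leq w/2$, then
$$0<\Im\K\lesssim\frac{b\,\exp(-|a|/2w)}{a^2+b^2},\qquad|\K|\lesssim\frac{\exp(-|a|/2w)}{|a|+b},\qquad|\K'|\lesssim\frac{\exp(-|a|/2w)}{a^2+b^2}.$$
Moreover $\Im\K\gtrsim b/(a^2+b^2)$ when $|a|\leq w$. The contributions with $|a|\geq w\log^2N$ are negligible everywhere below, and we omit them. Define
$$\Psi(\tau):=\int_{\Omega_1}\int_{\Omega_2}\K\big(x'-x+\tau(y-y')\big)\,d\mu_{\theta_0}(z')\,d\mu_{\theta_0}(z).$$
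Since $0<y-y'\leq2Lh$, this function is holomorphic with $\Im\Psi\geq0$ on the strip $0\leq\Im\tau\leq2|J|$.

We shall often exchange $\mu_{\theta_0}$ for $\mu_\theta$, where $\theta=\Re\tau\in G'$. On $\Omega_1\cup\Omega_2\cup\Omega_3$ these measures agree up to a factor $1+O(\beta)$, outside a set of mass $O(\zeta)$. For each of them, the integral of $|\K|$ in one variable is $O(L^2)$. So the exchange alters a double integral by $O(L^2\zeta)$, plus $O(\beta)$ times the integral of the absolute value of the integrand. In particular, $(*)$ and Harnack's inequality give
\begin{equation}\label{base}
\Im\Psi(\theta+i|J|)\gtrsim e\qquad(\theta\in J).
\end{equation}

Set $e':=L^{-\kappa/2}e$. The next lemma is where the tiling is used.

\begin{lemma}[The real part is nearly constant]\label{real}
There is a real number $c_*$ such that $|\Re\Psi(\theta)-c_*|\leq e'$ for all $\theta\in G''$.
\end{lemma}

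\begin{proof}
For a measure $\sigma$ write
$$B_n(\theta,\sigma):=\int_{\Omega_1}\int_{\Omega_n}\Re\K(\pi_\theta(z'-z))\,d\sigma(z')\,d\sigma(z).$$
The kernel is odd, so $B_1=0$. It also has integral zero, and $\pi_\theta\mu_\theta$ gives equal mass to all non-exceptional cells. Hence
\begin{equation}\label{sumzero}
|(B_2+B_3+B_4)(\theta,\mu_\theta)|\lessapprox\zeta+(R\varrho)^{-1}\lesssim\zeta.
\end{equation}

We begin with $B_4$. If $r\leq L^{-4}$, each pair in $\Omega_1\times\Omega_4$ is separated by a level of size $Lh$. Decompose the kernel dyadically. We use \eqref{max} at the widths from $\varrho$ to $Lr$, and \eqref{harnack} at the larger widths. This gives $|B_4|\lessapprox L^{30\alpha-\kappa}e$. If $r>L^{-4}$, then $h\geq2h_0/\beta$, so the relevant part of $\Omega_4$ has mass $O(\beta)$ by (iii). Then \eqref{outer} gives $|B_4|\lesssim\beta\mu_\theta(\Omega_1)/\varrho\lesssim\beta^{1/2}L^{10}e$.

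Only points with $\pi_{\theta_0}z\in I_+\cup I_-$ contribute to $B_3$. By \eqref{outer}, those above $\Lambda$ have $\mu_{\theta_0}$-mass $m\lesssim\beta^{-1/2}L^3e$. If both points lie in the strip given by (iv), then replacing $\theta$ by $\theta_0$ moves the argument of $\K$ by at most $\beta L^2r$. The points outside that strip have mass $O(\beta L^2r)$. Therefore
$$|B_3(\theta,\mu_{\theta_0})-B_3(\theta_0,\mu_{\theta_0})|\lesssim m\Big(L^2r\cdot\frac{\beta L^2r}{\varrho^2}+\frac{\beta L^2r}\varrho\Big)\lesssim\beta^{1/2}L^9e.$$

Finally, the integral of $|\K|$ over $\Omega_1\times\Omega_3$ is $O(L^2m)$. Its integral over $\Omega_1\times\Omega_2$ is $O(L^6e)$, by \eqref{harnack} and \eqref{max}. So exchanging $\mu_\theta$ for $\mu_{\theta_0}$ changes $B_2$ and $B_3$ by $O(\beta^{1/2}L^6e)$. Since $\beta^{1/2}=L^{-50}$ and $30\alpha<\kappa/2$, the lemma follows from \eqref{sumzero}, with $c_*=-B_3(\theta_0,\mu_{\theta_0})$.
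\end{proof}

\subsection{A better candidate}

Each pair in $\Omega_1\times\Omega_2$ is separated by some level $\Lambda'$ whose size satisfies $h\leq h'\leq Kh$ and $h'\sim y-y'$. Decompose $\Im\K$ dyadically and apply \eqref{harnack}. For $\theta\in G''$ and powers of two $\eta\leq|J|$, we obtain
\begin{equation}\label{imag}
\Im\Psi(\theta+i\eta)\lessapprox L^2\zeta+\sum_{\Lambda'}O_{\Lambda'}\big(\theta,\max(h'\eta,\varrho),t+6\big).
\end{equation}
By \eqref{max}, each term with $h'\eta\leq\varrho$ is at most $L^{30\alpha-\kappa}e$, which is smaller than $e'$ by a power of $N$. In particular $\Im\Psi(\theta+i\eta)<e'$ whenever $\eta\leq|J|/L^2$.

In view of \eqref{base}, there is thus a smallest power of two $\eta=\eta(\theta)\leq|J|$ with $\Im\Psi(\theta+i\eta)\geq e'$. By \eqref{imag}, some level $\Lambda'$ with $h'\eta>\varrho$ then satisfies
\begin{equation}\label{newe}
O_{\Lambda'}(\theta,h'\eta,t+6)\gtrapprox e'.
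\end{equation}
Pass to a set $G'''\subset G''$, with $|G'''|\gtrapprox|G'|$, on which $\eta$ and $\Lambda'$ are constant.

Let $\theta\in G'''$. By Harnack's inequality and the minimality of $\eta$, we have $\Im\Psi(\theta+is)\lesssim e'$ for $0<s\leq\eta$. Hence $|\Psi'(\theta+is)|\lesssim e'/s$. We integrate this over $|J|R^{-3}\leq s\leq\eta$. On the remaining range of $s$, the bound on $\K'$ shows that $\Psi$ changes by $O(1/R)$. Using Lemma \ref{real} and Harnack's inequality once more, we conclude that
$$|\Psi(\theta'+i\eta)-c_*|\leq e''\qquad\text{whenever }|\theta'-\theta|\leq\eta,$$
where $e''\sim e'\log N$.

We now use the classical argument behind Kolmogorov's weak-type inequality for conjugate functions. The function
$$u:=\Im\frac{-1}{\Psi-c_*+ie''}$$
is positive and harmonic on the strip. It is $O(1/e)$ on $J+i|J|$ by \eqref{base}, and so $\int_Ju(\theta+i\eta)\,d\theta\lesssim|J|/e$. It is $\gtrsim1/e''$ wherever $|\Psi-c_*|\leq e''$. Therefore the dyadic intervals of length $\eta$ that meet $G'''$ have total length $\lessapprox L^{-\kappa/2}|J|$. One of them, say $J'$, satisfies
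$$\frac{|G'''\cap J'|}{|J'|}\gtrapprox L^{\kappa/2}\frac{|G'|}{|J|}.$$

We have $\varrho<h'|J'|\leq Kr$. If $r\leq L^{-4}$, this is an admissible width for a candidate. If $r>L^{-4}$, we replace $J'$ by the densest of its dyadic subintervals of length $|J'|/K_0$. The width is then admissible, and by \eqref{harnack} the bound \eqref{newe} still holds at the new width, with $t+8$ in place of $t+6$.

In both cases $\Lambda'$, $J'$ and $t+10$, together with a threshold $\gtrapprox e'$, form a candidate. Since $h'/|J'|\geq h/|J|$, the ratio of its score to the maximal score is
$$\gtrapprox L^{\kappa/2}\,L^{-(1-\eps)\kappa/2}\,L^{-10\alpha}=L^{2\kappa\eps/5}.$$
For large $N$ this exceeds $1$, which is a contradiction. So \eqref{big} is impossible. This proves Proposition \ref{key}, and with it Theorem \ref{main}.

\end{document}
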